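\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{Finite Time Blowup for Incompressible Viscoelastic Fluids with Finite Extensibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth solutions of the three dimensional incompressible viscoelastic system can blow up in finite time. The result holds for every positive viscosity and for isotropic elastic energies with a logarithmic barrier at finite extension, including the convex energies of Gent and of Arruda and Boyce. The initial data are smooth, compactly supported perturbations of the equilibrium, and their energy can be arbitrarily small. There is no external force and no boundary. The elastic stress and the vorticity become unbounded through a self-similar implosion in a thin layer. The Hookean energy is not covered.
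\end{abstract}

\section{Introduction}

A polymer chain can be stretched only by a finite amount. Continuum models express this by an elastic energy which becomes infinite at a limiting strain. Such a barrier keeps the deformation bounded, and one might hope that, together with viscosity, it also keeps the flow smooth. We show that it does not.

We work in $\R^3$ with the system studied by Lei, Liu and Zhou \cite{LLZ}:
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\nabla\cdot v=0,\\
v_t+v\cdot\nabla v+\nabla p=\mu\Delta v+\nabla\cdot\big[\frac{\pa W(F)}{\pa F}F^T\big],\\
F_t+v\cdot\nabla F=\nabla vF.
\end{array}\right.
\end{equation}
The unknowns are the velocity $v$, the pressure $p$ and the deformation tensor $F$, and $\mu>0$ is the viscosity. Our conventions are $(\nabla v)_{ij}=\pa_jv_i$, $(\nabla\cdot F)_i=\pa_jF_{ij}$ and $|F|^2=\tr FF^T$. The $L^2(\R^3)$ norm is $\|\cdot\|$, and $A\sim B$ means $cB\le A\le CB$.

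For $\det F=1$ and $|F|^2<J$, where $J>3$, we assume that
\begin{equation}\label{W}
W(F)=-\kappa\log(J-|F|^2)+W_0(F),\qquad W(I)=0,\quad W(F)\ge c(|F|^2-3).
\end{equation}
Here $\kappa,c>0$, and $W_0$ is isotropic, frame indifferent and smooth near $\{\det F=1,\ |F|^2\le J\}$. A constant $W_0$ gives the Gent energy \cite{Gent}. The Arruda--Boyce energy \cite{AB} is determined by $dW/d\ell=\kappa\mathcal L^{-1}(\ell)$, where $\ell=|F|/\sqrt J$ and $\mathcal L(\beta)=\coth\beta-1/\beta$. It satisfies (\ref{W}) because $\mathcal L^{-1}(\ell)-(1-\ell)^{-1}$ is smooth up to $\ell=1$. Both energies are convex in $F$.

The initial data are $v=v_0$ and $F=F_0=I+E_0$, with $\sup|F_0|^2<J$ and the constraints of \cite{LLZ}:
\begin{equation}\label{con}
\nabla\cdot v_0=0,\quad \det F_0=1,\quad \nabla\cdot F_0^T=0,\quad F_{0lk}\pa_lF_{0ij}=F_{0lj}\pa_lF_{0ik}.
\end{equation}
The last three hold whenever $F_0\circ X=\nabla X$ for a volume preserving diffeomorphism $X$.

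We will prove that, for every $\mu>0$ and every energy (\ref{W}), there are data $v_0,E_0\in C_c^\infty(\R^3)$ whose solution blows up at a finite time $T$ (Theorem \ref{main}). The elastic stress at the origin grows like $(T-t)^{a-1}$ for a small $a>0$, and the maximum of the vorticity grows like $(T-t)^{-1/4}$. The velocity and the deformation remain bounded.

Near the equilibrium, (\ref{sys}) is well understood. Global classical solutions were obtained in \cite{LinLZ,LZ,CZ,LLZ}, and the theorem of \cite{LLZ} is stated for general isotropic energies. The small data theory has also been developed without viscosity \cite{ST,Lei}, uniformly in the viscosity \cite{CLLM}, and for discontinuous data \cite{HL}. For large data, global regularity is a basic open question \cite{HLL,WXYY}, and the known results are mainly continuation criteria. We refer to \cite{FZZ,WXYY} for the Hookean energy and to \cite{Peng} for the FENE-P model, which adds a relaxation term to the Gent stress. To our knowledge, no singularity from smooth data has been established for (\ref{sys}) with a convex energy. The recent blowup for the Navier--Stokes equations, announced by OpenAI and simplified in \cite{LR}, uses an external force and a different mechanism.

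Our starting observation is that a thin layer of incompressible material can change its area by changing its thickness. A layer stretched almost to its limit therefore carries two dimensional pressure waves, whose speed diverges at the limit. Radial waves can focus. We find a smooth focusing wave whose radius $(T-t)^a$ shrinks so slowly that it fits in a layer of thickness $(T-t)^{1/4}$. This thickness is much smaller than the radius and much larger than the viscous length $(T-t)^{1/2}$. Both the nonlocal pressure and the viscosity are then of lower order.

The closest earlier work is the theory of smooth implosion for compressible fluids by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2}; see also \cite{BCG,SWZ}. We take two ideas from it. One is to select a smooth profile by shooting between consecutive resonances at the sonic point. The other is to remove finitely many unstable modes by a topological argument.

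Two further ingredients are needed. First, we obtain the signs required for the shooting from the positivity of an inverse Laplace transform, without numerical computation. Second, the reduction to the layer is a singular limit which loses derivatives. We recover them by an energy estimate for the full system, built on time derivatives and the equipartition of kinetic and elastic energy.

Section 2 rewrites the system in suitable variables. Section 3 constructs the profile. Section 4 contains the initial data and the higher order energy estimates, and the blowup is proved in Section 5. In Section 6 we discuss data of small energy and the relation with the Hookean model.

\section{Basic Mechanics of Finite Extensibility}

After a change of the unit of time, which only alters $\mu$, we may take $\kappa=1$. Set $b=FF^T$ and $\Sigma=\frac{\pa W}{\pa F}F^T$. Both $W$ and $\Sigma$ are functions of $b$. Let $\Lambda>1$ solve $2\Lambda+\Lambda^{-2}=J$. The tensor
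\[
b_*=\diag(\Lambda,\Lambda,\Lambda^{-2})
\]
describes a horizontal sheet stretched to its limit. With $\nu=2(\Lambda-\Lambda^{-2})e^{-W_0(b_*)}$, define
\[
s=\nu e^{W},\qquad g=1/s,\qquad N=g\,(\Sigma-\Sigma_{33}I),\qquad I_h=\diag(1,1,0).
\]

\begin{lemma}\label{lem21}
The functions $g(b)$ and $N(b)$ are smooth across $\tr b=J$. They satisfy $g\sim J-\tr b$, $N(b_*)=I_h$, $N(I)=0$ and $N_{33}=0$. After a change of the pressure, solutions of (\ref{sys}) satisfy
\begin{equation}\label{red}
\left\{\begin{array}{l}
v_t+v\cdot\nabla v+\nabla p=\mu\Delta v+\nabla\cdot(sN),\\
s^{-2}(s_t+v\cdot\nabla s)=N:\nabla v,\\
b_t+v\cdot\nabla b=\nabla v\,b+b\nabla v^T.
\end{array}\right.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma_0$ be the stress of $W_0$. Then
\[
g=\nu^{-1}e^{-W_0}(J-\tr b),\qquad g\Sigma=\nu^{-1}e^{-W_0}\big(2b+(J-\tr b)\Sigma_0\big),
\]
which gives the first assertions. If $\dot b=Ab+bA^T$ and $\tr A=0$, these formulas give
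\begin{equation}\label{gdot}
\dot g=-N:A
\end{equation}
on both sides of $\tr b=J$. This is the second equation of (\ref{red}). The other two are immediate.
\end{proof}

From now on $W$ also denotes the function $W(F(t,x))=\log(s/\nu)$. We have $|b-I|^2\le CW$, and the energy law reads
\begin{equation}\label{law}
\frac{d}{dt}\Big(\frac12\|v\|^2+\int W\,dx\Big)+\mu\|\nabla v\|^2=0.
\end{equation}

The local theory is standard; compare \cite[Section 3]{LLZ}. While $g$ is bounded below, the stress can be treated as a source in the parabolic equation for $v$. For $k\ge3$, the quantity $X_k=\|(v,F-I)\|_{H^k}^2$ then satisfies
\[
X_k'\le C\big(1+\|v\|_{L^\infty}^2+\|\nabla(v,F)\|_{L^\infty}\big)X_k.
\]
Thus smooth data have a unique local smooth solution, which depends continuously on them. It continues as long as $s$, $v$ and $\nabla v$ are bounded and $\nabla^2v\in L^1_tL^\infty_x$, since these bounds control $\nabla F$.

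Write $x=(x_h,z)$, $r=|x_h|$, $v=(v_h,v_3)$, and let $\nabla_h$ be the horizontal gradient. A field is called \emph{symmetric} if it is equivariant under the rotations and reflections of $x_h$ and under $z\mapsto-z$. Symmetry is preserved by uniqueness. For symmetric solutions, $N_{13}$ and $N_{23}$ are odd in $z$.

If we formally put $N=I_h$ in (\ref{red}) and drop the pressure, viscosity and transport, we obtain
\begin{equation}\label{lim}
\pa_tv_h=\nabla_h(1/g),\qquad \pa_tg=-\nabla_h\cdot v_h.
\end{equation}
This reduction will be justified in Lemma \ref{err}.

\section{Self-Similar Implosion}

We place the singularity at $t=0$ and write $\tau=-t>0$. In this section a dot denotes $\xi\,d/d\xi$.

\begin{proposition}\label{prof}
There are arbitrarily small $a>0$ for which (\ref{lim}) has a solution
\[
g=\tau^{1-a}G(\xi),\qquad v_h=V(\xi)\,x_h/r,\qquad \xi=r/\tau^a,
\]
which is smooth for $\tau>0$. Moreover $V'(0)>0$ and
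\[
G\sim(1+\xi)^{1/a-1},\qquad 1+\dot G/G\ge c>0,\qquad |(\xi\pa_\xi)^jG|/G+|(\xi\pa_\xi)^jV|\le C_j.
\]
\end{proposition}

With $Y=a\xi G$, the equations (\ref{lim}) become
\[
\dot V=(Y-\dot Y)/Y^2,\qquad \dot V+V=Y/a-\dot Y.
\]
Put $P=Y^2$ and $q=Y(Y/a-V)-1$. Then $(1-P)(\dot P,\dot q)=(P',q')$, where
\begin{equation}\label{vf}
P'=-2Pq,\qquad q'=P-Pq/a-(1+q)^2.
\end{equation}
Orbits which are graphs over $P$ satisfy
\begin{equation}\label{abel}
(q^2)_P=q/a-1+(1+q)^2/P.
\end{equation}

Let $a<1$. The sonic point $(1,0)$ is a stable node of (\ref{vf}). Its eigendirections have slopes $q_-<1<q_+$, the roots of $2q^2-(2+1/a)q+1=0$, and its eigenvalues are $-2q_\pm$. The ratio $\rho=q_+/q_-$ increases to infinity as $a$ decreases to zero.

We have $q'=P-1$ on $q=0$, and $q'-P'=(1/a-1)P(1-P)$ on $q=P-1$. Hence the wedges
\[
\{P>0,\ P-1<q<0\},\qquad \{0<q<P-1\}
\]
are forward invariant. Since $P$ is monotone in each, their orbits tend to the node, necessarily with slope $q_-$. The point $(0,-1)$ has eigenvalues $2$ and $0$. Its unstable manifold is analytic and enters the first wedge with slope $(1+1/a)/2$. We call it $q_{\rm in}(P)$.

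\begin{lemma}\label{sep}
For all small $a$, (\ref{abel}) has a solution $q_*$ on $(1,\infty)$, lying in the second wedge, such that $(-1)^{j+1}q_*^{(j)}>0$ for all $j\ge1$. It has no analytic extension to $P=1$.
\end{lemma}

\begin{proof}
We look for
\begin{equation}\label{lap}
q_*=a-\frac{(1+a)^2}{1+2a}\int_0^\infty e^{-\zeta\lambda}\varphi(\lambda)\,d\lambda,\qquad \zeta=\frac{P}{a(1+2a)}.
\end{equation}
Set $\varkappa=2a/(1+2a)$ and $\theta=(1+a)^2/(1+2a)^2$, and let $*$ denote convolution on $[0,\infty)$. Then (\ref{abel}) is the Laplace transform of
\begin{equation}\label{volt}
(1+\varkappa\lambda)\varphi=1-(2-\varkappa)\,1*\varphi+\theta\big(1*\varphi*\varphi+\lambda(\varphi*\varphi)\big).
\end{equation}
This equation has a unique smooth solution on $[0,\infty)$. Indeed, a contraction gives it near zero, and the equation is linear on $[L,2L]$ once $\varphi$ is known on $[0,L]$.

\textbf{Step 1.} We prove that $\varphi\ge1/4$. Put $\gamma=3\varphi+2\lambda\varphi'$, so that
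\[
\varphi(\lambda)=\frac1{2\lambda}\int_0^\lambda\sqrt{\omega/\lambda}\,\gamma(\omega)\,d\omega.
\]
Differentiating (\ref{volt}) gives
\begin{equation}\label{volt2}
(1+\varkappa\lambda)\varphi'+2\varphi=\theta\,\varphi*\gamma.
\end{equation}
Equivalently,
\begin{gather*}
(1+\varkappa\lambda)\gamma(\lambda)=\int_0^\lambda k_\varphi(\lambda,\omega)\gamma(\omega)\,d\omega,\\
k_\varphi=2\theta\lambda\varphi(\lambda-\omega)+\frac{3-(4-3\varkappa)\lambda}{2\lambda}\sqrt{\omega/\lambda}.
\end{gather*}
We compare with
\[
\varphi_0=\tfrac14(1+3e^{-x}),\qquad \gamma_0=\tfrac34\big(1+(3-2x)e^{-x}\big)>0,\qquad x=8\lambda/3.
\]

First, $k_{\varphi_0}\ge0$ for small $a$. With $u=1/\lambda$ and $d=\lambda-\omega$, it suffices to check that
\[
\theta\varphi_0(d)\ge u(1-\tfrac34u)\sqrt{1-du}\qquad\text{for }u\le\tfrac43.
\]
If $d\le3/4$, the right side is at most $1/3$, while $\varphi_0(d)\ge(1+3e^{-2})/4>1/3$. If $d\ge3/4$, its square is at most $\max u^2(1-\frac34u)^3=192/3125<1/16$, while $\varphi_0>1/4$. So the inequality holds for $\theta$ near $1$.

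Second, $\varphi_0$ is a strict subsolution of (\ref{volt2}) for $\lambda>0$. Direct integration gives
\begin{gather*}
\varphi_0'+2\varphi_0=\tfrac12(1-e^{-x}),\\
\varphi_0*\gamma_0=\tfrac3{128}\big[3x+12(1-e^{-x})+(33x-9x^2)e^{-x}\big].
\end{gather*}
The second expression minus the first, multiplied by $128e^x/x$, equals
\[
\frac{(9x-28)e^x+28+99x-27x^2}{x}=80-32x-\frac{x^2}6+\frac{x^3}3+\frac{17x^4}{120}+\frac{13x^5}{360}+\cdots,
\]
where all omitted coefficients are positive. This is positive for $x\le2$. For $x\ge2$ we have $x^3/3-x^2/6\ge x^3/4$. The convex function $x^3/4+17x^4/120+13x^5/360$ lies above its tangent $27+36.675(x-3)$, so the sum is at least $4.675x-3.025>0$. The ratio $\varphi_0*\gamma_0/(\varphi_0'+2\varphi_0)$ therefore exceeds $1$. It tends to $9/4$ at zero and to infinity at infinity, so it exceeds $1/\theta$ everywhere when $a$ is small. As $\varphi_0'<0$, we conclude that
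\[
(1+\varkappa\lambda)\gamma_0<\int_0^\lambda k_{\varphi_0}\gamma_0\,d\omega.
\]

The functions $\varphi$ and $\varphi_0$ agree to first order at zero, and $\varphi''(0)=4+3\theta+2\varkappa>16/3=\varphi_0''(0)$. Thus $\gamma>\gamma_0$ for small $\lambda>0$. Up to a first positive zero of $\gamma-\gamma_0$ we would have $\varphi\ge\varphi_0$, hence $k_\varphi\ge k_{\varphi_0}\ge0$. The last inequality would then give $\gamma>\gamma_0$ at that zero. So there is none, and $\varphi\ge\varphi_0\ge1/4$.

\textbf{Step 2.} By (\ref{volt}) and positivity, $A_L=\int_0^Le^{-\zeta\lambda}\varphi\,d\lambda$ satisfies
\[
A_L\le\zeta^{-1}+(\zeta^{-1}+\varkappa^{-1})A_L^2.
\]
Continuity in $L$ gives $A_L\le2/\zeta$ for large $\zeta$. Hence (\ref{lap}) converges for large $P$ and defines an orbit in the second wedge. This orbit continues analytically to all $P>1$ and tends to the node.

Let $P_c\ge0$ be the abscissa of convergence in (\ref{lap}). Since $\varphi\ge0$, Landau's theorem \cite[Chapter II, Section 5]{Widder} says that $P_c$ is a singular point of $q_*$. Thus $P_c\le1$, and the signs of the derivatives follow.

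Suppose that $q_*$ is analytic at $1$. Then $P_c<1$, and $q_*$ is negative and increasing on $(P_c,1)$. It is bounded there, because (\ref{abel}) gives $-(q_*^2)_P\le1+|q_*|/a$. As $\varphi\ge1/4$, this forces $P_c>0$. But then (\ref{abel}) is regular at $(P_c,q_*(P_c+))$, and $q_*$ is analytic at $P_c$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prof}]
We use the Poincar\'e--Dulac theorem for analytic families \cite[Section 36]{Arnold}. For $\rho$ near an integer $j\ge2$, there are analytic coordinates $(\mathsf u,\mathsf v)$ at the node, depending analytically on $\rho$, in which the orbits satisfy
\[
\mathsf u\,d\mathsf v/d\mathsf u=\rho\,\mathsf v-\mathsf r(\rho)\,\mathsf u^j.
\]
Near a noninteger $\rho$ the same holds with $\mathsf r=0$. We orient them so that $\mathsf u$ increases with $P$ in the slow direction and $\mathsf v$ increases with $q$. The orbits of slope $q_-$ are
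\[
\mathsf v=\frac{\mathsf r\,\mathsf u^j}{\rho-j}+C|\mathsf u|^\rho\quad(\rho\ne j),\qquad
\mathsf v=\mathsf u^j(C-\mathsf r\log|\mathsf u|)\quad(\rho=j).
\]
For noninteger $\rho$, exactly one of them is analytic. Call it $q_A$; it corresponds to $C=0$.

Take $\rho=j$ large. Since $q_*$ is not analytic at the node, $\mathsf r(j)\ne0$. As $P\downarrow1$, the derivative $q_*^{(j)}$ tends to infinity with the sign of $\mathsf r(j)$. Lemma \ref{sep} therefore gives $(-1)^{j+1}\mathsf r(j)>0$.

Now evaluate the orbit $q_{\rm in}$ at a fixed small $\mathsf u_0<0$. Its coordinate $\mathsf v$ is bounded for $\rho$ near $j$, and $\mathsf r(j)\mathsf u_0^j<0$. Its constant $C$ thus tends to $+\infty$ as $\rho\downarrow j$ and to $-\infty$ as $\rho\uparrow j$. So $q_{\rm in}$ lies above $q_A$ near the left end of $(j,j+1)$, and below $q_A$ near the right end. Both conditions are open in $\rho$. Consequently $q_{\rm in}=q_A$ for some $\rho\in(j,j+1)$.

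Fix such a $\rho$ with $j$ odd. For $P>1$ we have $q_*-q_A=C_*(P-1)^\rho+\cdots$ with $C_*\ne0$, and this term dominates $q_*^{(j+1)}$ at the node. Since $q_*^{(j+1)}<0$, we get $C_*<0$, and so $q_A>q_*>0$. The solution $q_A$ then exists for all $P>1$. From (\ref{abel}),
\[
2(q_A-q_*)_P=\Big(\frac1P+\frac{1-1/P}{q_Aq_*}\Big)(q_A-q_*),
\]
so $q_A\to\infty$. For $k=q_A/P$, (\ref{abel}) now gives $2Pk_P=1/a-k+o(1)$, and hence $k\to1/a$.

Let $q$ be the resulting analytic solution on $[0,\infty)$. The function $q/(P-1)$ is analytic and lies between two positive constants. Define $P(\xi)$ by $\dot P=2Pq/(P-1)$, and recover
\[
G=\sqrt P/(a\xi),\qquad V=Y/a-(1+q)/Y.
\]
Near zero, $P$ is an analytic function of $\xi^2$ with a simple zero. Thus $G$ is even and positive, $V$ is odd, and $V'(0)=(1-a)G(0)/2$. Also $1+\dot G/G=q/(P-1)\ge c$.

In the variables $k$ and $u=1/P$ the system is
\[
(1-u)\dot k=k/a-u+(u+k)^2-2k^2,\qquad (1-u)\dot u=-2ku,
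\]
and $(1/a,0)$ is a hyperbolic sink. Hence $\dot Y/Y\to1/a$ exponentially in $\log\xi$, with all derivatives. Together with $\dot V=(1-\dot Y/Y)/Y$, this proves the remaining bounds.
\end{proof}

Fix such a profile with $a<1/10$. We let the layer at height $z$ implode with a delay $z^4$:
\[
\bar g=1/\bar s=(\tau+z^4)^{1-a}G(\xi),\qquad \bar v=V(\xi)\,x_h/r,\qquad \xi=r/(\tau+z^4)^a.
\]
This pair solves (\ref{lim}) for each $z$. For $\pa^\alpha=\pa_t^{\alpha_0}\pa_1^{\alpha_1}\pa_2^{\alpha_2}\pa_z^{\alpha_3}$, set
\begin{gather*}
[\alpha]=\alpha_0+a(\alpha_1+\alpha_2)+\alpha_3/4,\qquad D^\alpha=\tau^{[\alpha]}\pa^\alpha,\\
\Theta=\tau+z^4+r^{1/a},\qquad \Theta_1=\min(\Theta,1).
\end{gather*}
Then, for some $c_0\in(0,a]$,
\begin{equation}\label{sym}
\bar g\sim\Theta^{1-a},\qquad \frac{|\pa^\alpha\bar g|}{\bar g}+|\pa^\alpha\bar v|\le C_\alpha\Theta^{-[\alpha]},\qquad \tau\pa_t\log\bar s\le1-c_0.
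\end{equation}
For horizontal derivatives this is Proposition \ref{prof}. Time derivatives are converted into horizontal ones by (\ref{lim}), and the chain rule handles $\pa_z$. The last inequality follows from $(\tau+z^4)\pa_t\log\bar s=1-a(1+\dot G/G)$.

\section{Initial Data and Higher Order Energy Estimates}

We start at $t_0=-\tau_0$, with $\tau_0$ small. Put
\[
y=(x_h/\tau^a,\ z/\tau^{1/4}),\qquad \Omega=\{|y_h|<R,\ |y_3|<1\},
\]
and let $\|h\|_y=\tau^{-a-1/8}\|h\|$ be the $L^2$ norm in $y$. The deviation from the profile is
\[
f=(w,\phi)=\big(v_h-\bar v,\ \log(s/\bar s)\big).
\]
At $t=t_0$, and on a fixed ball, we write $h=O_*(\omega)$ if $h$ and its iterated derivatives along
\[
(r^2+\tau_0^{2a})^{1/2}\nabla_h,\qquad (z^2+\tau_0^{1/2})^{1/2}\pa_z
\]
are $O(\omega)$, uniformly in $\tau_0$. In particular, all $y$-derivatives of $h$ are then $O(\omega)$.

\begin{lemma}\label{data}
Let $R\ge1$ and $0<\delta\le a/8$. Let $\cU$ be a finite dimensional normed space of smooth symmetric pairs $(w,\phi)(y)$. For small $\tau_0$ there are smooth symmetric data $(v_0,E_0)$ satisfying (\ref{con}), supported in a fixed ball and depending continuously on $U\in\cU$, $|U|\le2$, such that at $t=t_0$:
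\begin{enumerate}
\item[(i)] $g\ge c\Theta_1^{1-a}$, $\|b\|_{C^2}\le C$, $v=O_*(1)$, $g=O_*(\Theta_1^{1-a})$ and $b-b_*=O_*(\Theta_1^{3/4})$;
\item[(ii)] $\|D^\alpha(v,W)\|_y+\tau^{-1/2}\|D^\alpha b\|_y\le C_\alpha$ whenever $\alpha_0\ge1$;
\item[(iii)] $f=O_*(\tau_0^\delta)$ where $\Theta\le\tau_0^{1/2}$, and $f=\tau_0^\delta U+O_*(\tau_0^{2\delta})$ on $\Omega$.
\end{enumerate}
Up to any fixed order, and for $\tau_0$ small enough, the constants in (i) and (ii) are independent of $R,\delta,\cU$. Those in (i) are also independent of $\mu$.
\end{lemma}

\begin{proof}
For a symmetric scalar $\psi$, consider the divergence free field
\[
\cV[\psi]=\Big(-\frac{x_h}2\pa_z(z\psi),\ z\big(1+\frac r2\pa_r\big)\psi\Big).
\]
Put $\cG\psi=-\nabla_h\cdot\cV_h[\psi]=(1+\frac r2\pa_r)(1+z\pa_z)\psi$. We have
\begin{gather*}
\cG^{-1}h=\int_0^1\!\!\int_0^12\theta_1h(\theta_1x_h,\theta_2z)\,d\theta_1d\theta_2,\\
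\cV[\cG^{-1}h]=\Big(-x_h\int_0^1\theta h(\theta x_h,z)\,d\theta,\ z\int_0^1h(x_h,\theta z)\,d\theta\Big).
\end{gather*}
These averages replace a bound $O_*(\omega)$ by the corresponding average of $\omega$. So, for $\bar\psi=\cG^{-1}\bar g$ and spatial $\beta$ with $|\beta|\le3$, (\ref{sym}) gives
\begin{equation}\label{psib}
\pa^\beta\bar\psi=O_*(\Theta^{1-a-[\beta]}),\qquad \pa^\beta\cV[\bar\psi]=O_*(\Theta^{1-|\beta|/4}).
\end{equation}
Likewise $\cV_h[\bar\psi_t]=\bar v$ and $\cV_3[\bar\psi_t]=O_*(1)$, and $\bar\psi_t=O_*(1)$ away from the origin.

Choose a small $\varepsilon_1$, then a small $r_1$, and an integer $n\ge1/a$. Take a smooth nondecreasing function $\psi_1(|x|)$ with the following properties, where a dot denotes $d/d\log|x|$. Near zero it is a positive multiple of $|x|^{2n}$. On $|x|\le r_1$, the second logarithmic derivative of $\log\psi_1$ lies in $[-1,0]$. It equals $\varepsilon_1$ on $[r_1,4r_1]$. After that it rises to the constant $\log\Lambda$, with $|\dot\psi_1|+|\ddot\psi_1|\le\varepsilon_1^2$. On $|x|\le4r_1$ we then have $|\nabla\cV[\psi_1]|\le C\psi_1$ and
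\[
\cG\psi_1=\psi_1+\frac{z^2+r^2/2}{|x|^2}\dot\psi_1+\frac{r^2z^2}{2|x|^4}(\ddot\psi_1-2\dot\psi_1)\ge\frac12\psi_1.
\]
Also $\psi_1=O_*(\Theta^2)$.

Let $\chi(|x|/r_1)$ be a cutoff equal to $1$ for $|x|\le2r_1$ and to $0$ for $|x|\ge3r_1$. Let $\chi_1(y)$ be a symmetric cutoff equal to $1$ near $\overline\Omega$. For $U=(w_U,\phi_U)$, set at $t=t_0$
\begin{gather*}
v_0=\cV\big[\chi\bar\psi_t-\tau_0^\delta\chi_1\cG^{-1}(\nabla_h\cdot w_U)\big],\\
\psi=\chi\bar\psi+\psi_1-\tau_0^\delta\chi_1\cG^{-1}(\bar g\phi_U).
\end{gather*}
The terms containing $U$ obey the same bounds as the profile terms, with an extra factor $O(\tau_0^\delta)$. The assertions about $v_0$ follow.

Let $\Phi_\theta$ be the flow of $\cV[\psi]$. Define $X=\Phi_1\circ b_*^{1/2}$ and $F_0\circ X=\nabla X$. The map $X$ preserves volume, and it is the identity for large $|x|$. Since $\cV[\psi]=(x_hA,zB)$ with $A,B=O_*(\Theta^{1-a})$, composition with $\Phi_\theta$ preserves our bounds. It changes a function of class $O_*(\Theta^d)$ by $O_*(\Theta^{d+1-a})$. The bounds on $b$ now follow from (\ref{psib}).

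Trajectories starting in $|x|\le3r_1/2$ stay in $|x|\le2r_1$. Along them, $g(b_*)=0$ and (\ref{gdot}) give
\[
g\circ\Phi_1=\int_0^1(\cG\psi)\circ\Phi_\theta\,d\theta+O(\Theta^{3/2}+\psi_1^2)\ge c(\Theta^{1-a}+\psi_1).
\]
The same identity, differentiated, gives $g=\cG\psi+O_*(\Theta^{3/2})$ there. This proves (iii).

The other trajectories stay in $|x|\ge r_1$, where
\[
\nabla\cV[\psi]=\psi_1\diag(-\tfrac12,-\tfrac12,1)+O(\varepsilon_1^2+r_1^3).
\]
At their endpoints $\tr b=2\Lambda e^{-d}+\Lambda^{-2}e^{2d}+O(\varepsilon_1^2+r_1^3)$ with $d\in[\varepsilon_1,\log\Lambda]$. Hence $\tr b\le J-c\varepsilon_1$, and (i) is proved.

For (ii), let $\mathcal H$ be the class of functions bounded in every $H^j_y$, uniformly in $\tau_0$. It is preserved by the Leray projector $\mathbb P$ and by multiplication with functions having bounded $y$-derivatives. Its elements have bounded $y$-derivatives. Since $\|(\Theta/\tau)^{a-1}\|_y\le C$, (i) shows that
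\[
\tau^{1-a}sN,\qquad \tau^{3/4}sN_{i3},\qquad \tau^{1/4}(v,\nabla_yW,b-I)
\]
belong to $\mathcal H$. The equations (\ref{red}) then give $\tau(v_t,W_t)\in\mathcal H$ and $\tau b_t\in\tau^{1/2}\mathcal H$. These two facts show that applying $\tau\pa_t$ keeps the displayed quantities in $\mathcal H$. Induction on $\alpha_0$ proves (ii).
\end{proof}

For the rest of this section, suppose that the solution exists on $[t_0,t_1]$, $t_1<0$, and satisfies
\begin{equation}\label{boot}
|v|+\sum_{1\le|\beta|\le3}|D^\beta(v,W)|\le K,\qquad K^{-1}\le s\,\Theta_1^{1-a}\le K,\qquad \tau W_t\le1.
\end{equation}
Constants may depend on $K$ and $\mu$, but not on $\tau_0$, $t_1$ or $U$.

For $j\le3$, the bound $|\nabla^jv|\le C\tau^{-j/4}$ is integrable in time. The equation for $b$ thus gives $\|b\|_{C^2}\le C$, $|b_t|\le C\tau^{-1/4}$ and $|b-b(t_0)|\le C\tau_0^{3/4}$. By symmetry $b(t,0)=\diag(d,d,d^{-2})$, with $d$ near $\Lambda$, so $|b(t,0)-b_*|\le Cg(t,0)\le C\tau^{1-a}$. Using also the oddness of $N_{i3}$ in $z$, we find
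\begin{equation}\label{Nb}
|N-I_h|\le C\Theta_1^a,\qquad |DN|\le C\tau^a,\qquad |N_{i3}|+|DN_{i3}|\le C\Theta_1^{1/4}.
\end{equation}
In particular,
\begin{equation}\label{Nb2}
\tau^{1-a}s\,|DN|+\tau^{3/4}s\,|DN_{i3}|\le C\tau^a.
\end{equation}

\begin{proposition}\label{top}
Assume (\ref{boot}). For every $k$, if $\tau_0$ is small enough, then
\[
\sum_{|\alpha|\le k}\int_{t_0}^{t_1}\tau\,\|D^\alpha(v,W,b-I)\|^2\,dt\le C_k.
\]
\end{proposition}

The point is that the power of $\tau$ does not depend on $k$.

\begin{proof}
Write $\tn h^2=\int_{t_0}^{t_1}\tau\|h\|^2dt$ and
\[
\cE_\alpha=\tn{D^\alpha v}+\tn{s^{-1}D^\alpha s}+\tn{\tau^{\frac{a-1}2}D^\alpha b}+\tn{\tau^{\frac12}\nabla D^\alpha v}+|t_1|\,\|D^\alpha v(t_1)\|.
\]
For $\alpha=0$, use $W$ and $b-I$ in the second and third terms. Let $\cS_k=\sum_{|\alpha|\le k}\cE_\alpha$. The energy law (\ref{law}) and $0\le W\le C|\log\tau|$ give $\cS_0\le C$. For $|\alpha|=k\ge1$ we shall prove
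\begin{equation}\label{goal}
\cE_\alpha\le C\cR_\alpha,\qquad \cR_\alpha=1+\cS_{k-1}+\tau_0^{a/2}\cS_k+\sum_{i\ge1,\ \alpha_i\ge1}\cE_{\alpha-e_i+e_0}.
\end{equation}
The last sum involves one more time derivative than $\alpha$. Descending induction on $\alpha_0$ therefore gives $\cS_k\le C(1+\cS_{k-1})+C\tau_0^{a/2}\cS_k$. Induction on $k$ then bounds $\cS_k$.

Products will be estimated on \emph{boxes}. A box is the product of a time interval on which $\tau$ varies by a factor $2$ and a spatial rectangle with sides $\tau^a,\tau^a,\tau^{1/4}$. We rescale it to the unit cube and use Moser's inequality
\[
\|\pa^\beta h_1\,\pa^\gamma h_2\|_{L^2}\le C\big(\|h_1\|_{L^\infty}\|h_2\|_{H^j}+\|h_2\|_{L^\infty}\|h_1\|_{H^j}\big),\qquad |\beta|+|\gamma|\le j,
\]
together with its versions for several factors and for compositions. On a box, $s$ is comparable to a constant $s_Q$, and $\tilde s=s/s_Q$ has bounded derivatives up to order three. The bound on $\cS_k$ thus also controls $D^\alpha W$, and it proves the proposition.

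To cover $[t_0,t_1]\times\R^3$ by boxes ending no later than $t_1$, we extend $(v,W,b)$ to $\tau_0\le\tau\le2\tau_0$ by Taylor polynomials of degree $k$ in $t$. By Lemma \ref{data}, this only changes the constants in (\ref{Nb}), (\ref{Nb2}) and the sup bounds, and it adds $O(1)$ to the norms.

\textbf{Step 1.} The differentiated equations. We claim that
\begin{gather}
\pa^\alpha v_t+\nabla\pa^\alpha p-\mu\Delta\pa^\alpha v-\nabla\cdot(N\pa^\alpha s)=f_1+\nabla\cdot f_2,\label{d1}\\
s^{-2}(\pa_t+v\cdot\nabla)\pa^\alpha s-N:\nabla\pa^\alpha v=2(1+\alpha_0)s^{-2}W_t\,\pa^\alpha s+s^{-1}f_3,\label{d2}\\
\tn{\tau^{1+[\alpha]}(f_1,f_3)}+\tn{\tau^{1/2+[\alpha]}f_2}\le C\cR_\alpha.\label{d3}
\end{gather}
For $k=1$ the factor $2(1+\alpha_0)$ is replaced by $2$, which is only more favorable.

Take $f_2=s\pa^\alpha N-\pa^\alpha(v\otimes v)$. Its bound follows from $\tau^{1/2}s\le C\tau^{a/2}\tau^{(a-1)/2}$. The remainder $f_1$ is a sum of terms $\pa_i(\pa^\beta s\,\pa^\gamma N_{li})$ with $\beta+\gamma=\alpha$ and $\beta,\gamma\ne0$. Let $\ell_1=\ell_2=\tau^a$ and $\ell_3=\tau^{1/4}$. On a box, $\tau^{1+[\alpha]}$ times such a term has norm at most
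\[
C\frac{\tau s_Q}{\ell_i}\Big(\|DN_{li}\|_{L^\infty}\|D\tilde s\|_{H^{k-1}}+\|Db\|_{H^{k-1}}\Big).
\]
By (\ref{Nb2}) and the weight on $b$ in $\cE_\alpha$, the sum over boxes is at most $C(1+\tau_0^a\cS_k)$. The contribution of $\pa^\alpha(N:\nabla v)-N:\nabla\pa^\alpha v$ to $f_3$ has the same bound, with $v$ in place of $\tilde s$. The transport commutator carries a factor $\tau/\ell_i\le\tau^{3/4}$.

It remains to expand $\pa^\alpha(s^{-2}s_t)=-\pa^{\alpha+e_0}(1/s)$. For $k\ge2$, the terms containing a derivative of order at least $k$ are
\[
s^{-2}\pa^\alpha s_t-2(1+\alpha_0)s^{-3}s_t\,\pa^\alpha s-2s^{-3}\sum_{i\ge1}\alpha_i\,\pa_is\,\pa^{\alpha-e_i+e_0}s.
\]
The sum is controlled by the last part of $\cR_\alpha$. In all other terms every factor has order at most $k-1$. We bound the first order factors in $L^\infty$ and apply Moser's inequality to $D^2\tilde s$. This gives $C(1+\cS_{k-1})$ and proves (\ref{d3}).

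\textbf{Step 2.} The energy inequality. Test (\ref{d1}) with $\pa^\alpha v$ and (\ref{d2}) with $\pa^\alpha s$. The terms containing $N$ cancel. Multiply by $\tau^{2+2[\alpha]}$, integrate in time, and use $\tau W_t\le1$. With $\cK=\tn{D^\alpha v}^2$ and $\cP=\tn{s^{-1}D^\alpha s}^2$, we obtain
\begin{multline}\label{en}
(1+[\alpha])(\cK+\cP)+\mu\tn{\tau^{1/2}\nabla D^\alpha v}^2+\tfrac12|t_1|^2\|(D^\alpha v,s^{-1}D^\alpha s)(t_1)\|^2\\
\le(2\alpha_0+1)\cP+C\cR_\alpha(\cE_\alpha+\cR_\alpha).
\end{multline}
If $\alpha_0=0$, the first term on the right is absorbed.

\textbf{Step 3.} Equipartition. Let $\alpha=\beta+e_0$. Equation (\ref{d2}) for $\beta$, or (\ref{red}) if $\beta=0$, gives
\[
s^{-2}\pa^\alpha s=N:\nabla\pa^\beta v+s^{-1}f_4,\qquad \tn{\tau^{[\alpha]}f_4}\le C\cR_\alpha.
\]
On the other hand, testing (\ref{d1}) with $\pa^\beta v$ gives
\begin{multline*}
\int\pa^\alpha s\,N:\nabla\pa^\beta v\,dx=\|\pa^\alpha v\|^2-\frac d{dt}(\pa^\alpha v,\pa^\beta v)\\
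-\mu(\nabla\pa^\alpha v,\nabla\pa^\beta v)+(f_1,\pa^\beta v)-(f_2,\nabla\pa^\beta v).
\end{multline*}
Integrate with the weight $\tau^{1+2[\alpha]}$. Every term on the right except the first contains a factor controlled by $\cE_\beta\le\cS_{k-1}$ or by the data. Hence
\[
\cP\le\cK+C\cR_\alpha(\cE_\alpha+\cR_\alpha).
\]
In (\ref{en}) we may now replace $(2\alpha_0+1)\cP$ by $(\alpha_0+\frac12)(\cK+\cP)$. This is absorbed because $[\alpha]\ge\alpha_0$.

\textbf{Step 4.} The deformation. Apply $\pa^\alpha$ to the last equation of (\ref{red}) and test with $\tau^{1+a+2[\alpha]}\pa^\alpha b$. The term with $\nabla\pa^\alpha v$ is controlled by the dissipation, with a factor $\tau^{a/2}$. The commutators carry the factor $\tau^{(1+a)/2-1/4}$. Thus $\tn{\tau^{(a-1)/2}D^\alpha b}\le C(1+\tau_0^{a/2}\cS_k)$. This completes the proof of (\ref{goal}).
\end{proof}

By Proposition \ref{top}, the rescaled $H^k$ norms of $(v,W,b)$ on each box are at most $C\tau^{-2}$. We interpolate on boxes with (\ref{boot}) and (\ref{Nb}), and on dyadic time slabs with (\ref{law}). Given any $j$ and $\epsilon>0$, taking $k$ large yields, for $1\le|\alpha|\le j$,
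\begin{equation}\label{int}
\begin{gathered}
\|D^\alpha(v,W,b)\|_{L^2\cap L^\infty}\le C\tau^{-\epsilon},\qquad |D^\alpha s|\le C\tau^{-\epsilon}s,\\
|D^\alpha N|\le C\tau^{-\epsilon}\Theta_1^a,\qquad |D^\alpha N_{i3}|\le C\tau^{-\epsilon}\Theta_1^{1/4}.
\end{gathered}
\end{equation}

\begin{lemma}\label{err}
Assume (\ref{boot}), and define
\[
\mathsf e_1=\tau\big(v_t-(\nabla_hs,0)\big),\qquad \mathsf e_2=\tau(W_t-s\nabla_h\cdot v_h).
\]
For every $j$, if $\tau_0$ is small enough, then $|D^\alpha(\mathsf e_1,\mathsf e_2)|\le C\tau^{a/2}$ for $|\alpha|\le j$.
\end{lemma}

\begin{proof}
We use (\ref{int}) with a larger $j$ and a small $\epsilon$. Since $\mathsf e_2=\tau s(N-I_h):\nabla v-\tau v\cdot\nabla W$, its derivatives are $O(\tau^{a-C\epsilon})$. Next,
\[
\mathsf e_1=\mathbb P\big[\tau\nabla\cdot(s(N-I_h))+\tau\mu\Delta v-\tau v\cdot\nabla v\big]+(\mathbb P-1)(\tau\nabla_hs,0).
\]
Where $\Theta\le1$, the scaled derivatives of the first term in the bracket are at most $C\tau^{a-C\epsilon}(\Theta/\tau)^{a-3/4}$, and $\|(\Theta/\tau)^{a-3/4}\|_y\le C$. Its part in $\Theta\ge1$ and the other two terms are $O(\tau^{1/2-C\epsilon})$ in $L^2(dx)$. They are therefore $O(\tau^{3/8-a-C\epsilon})$ in $L^2(dy)$. As $\mathbb P$ is bounded on $H^j_y$, Sobolev's inequality gives the required bound.

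In the same way, $\|D^\alpha(\tau\nabla_hs)\|_y\le C\tau^{-C\epsilon}$. Let $\zeta$ be the Fourier variable dual to $y$, and put $\varepsilon=\tau^{1/4-a}$. On horizontal gradients, the symbol of $\mathbb P-1$ has size
\[
M=\frac{\varepsilon|\zeta_h|}{(\varepsilon^2|\zeta_h|^2+\zeta_3^2)^{1/2}},\qquad \int M^2\,d\zeta_3=\pi\varepsilon|\zeta_h|.
\]
By the Cauchy--Schwarz inequality, $\mathbb P-1$ maps such fields from $H^2_y$ to $L^\infty$ with norm $O(\varepsilon^{1/2})$. The last term is thus $O(\tau^{1/8-a/2-C\epsilon})$. This suffices because $a<1/10$.
\end{proof}

\section{Finite Time Blowup}

We now show that, for one value of $U$, the solution follows the profile up to $t=0$.

Fix $K$ large in terms of the constants in (\ref{sym}) and in Lemma \ref{data}(i), (ii). Then fix $R$ so that the second bound in (\ref{boot}) implies
\begin{equation}\label{R}
\bar s+\sqrt{s\bar s}\le\tfrac12aR\,\tau^{a-1}.
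\end{equation}
The linearization of (\ref{lim}) at the profile is the symmetric hyperbolic system
\begin{equation}\label{lin}
w_t=\nabla_h(\bar s\phi),\qquad \phi_t=\bar s\,\nabla_h\cdot w+\phi\,\pa_t\log\bar s.
\end{equation}
In the variables $y$ and $\sigma=-\log\tau$ it is autonomous, and we write it as $\pa_\sigma f=Lf$. By (\ref{R}), no characteristic enters $\Omega$. Extending the data to $\R^3$, solving, and restricting to $\Omega$ therefore defines a strongly continuous semigroup on the space $H$ of symmetric pairs in $H^m(\Omega)$. Fix an integer $m\ge4/c_0$.

\begin{lemma}\label{spec}
There are $\delta\in(0,a/8]$, a finite rank projection $\Pi$ on $H$ commuting with $e^{\sigma L}$, and a Euclidean norm $|\cdot|$ on $\Pi H$, such that
\[
\|e^{\sigma L}(1-\Pi)\|\le Ce^{-2\delta\sigma},\qquad \langle Lh,h\rangle\ge-\tfrac\delta2|h|^2\quad(h\in\Pi H).
\]
\end{lemma}

\begin{proof}
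Solve (\ref{lin}) in $\R^3$ from $\tau=1$, after extending the data boundedly in both $H^m$ and $H^{m-1}$. With $S=\bar s\phi$, the system reads
\[
w_t=\nabla_hS,\qquad (\bar s^{-2}S)_t=\nabla_h\cdot w.
\]
For $|\alpha|=m$, the pair $\pa^\alpha(w,S)$ satisfies (\ref{d1}) and (\ref{d2}) with the coefficients $\bar s$, $\log\bar s$ and $I_h$ in place of $s$, $W$ and $N$. There is no pressure, viscosity or transport, and $f_1=f_2=0$. The term $f_3$ consists of the derivatives $\pa^{\alpha-e_i+e_0}S$, as before, and of lower order terms.

Repeat Steps 2 and 3 above with the weight $\tau^{2[\alpha]-4}$ in place of $\tau^{2[\alpha]+2}$, and use $\tau\pa_t\log\bar s\le1-c_0$. After the absorption, the coefficient of $\cK+\cP$ is at least
\[
[\alpha]-2-(1-c_0)\alpha_0-1\ge c_0m-3>0.
\]
On a bounded interval of $\sigma$, the ordinary energy estimate bounds all lower order terms by the $H^{m-1}$ norm of the data. Descending induction on $\alpha_0$ gives a decay factor $\tau^2$ in $L^2(dx)$ for the rest. Passing to $L^2(dy)$, we obtain
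\[
\|e^{\sigma L}h\|_{H^m(\Omega)}\le Ce^{-\sigma}\|h\|_{H^m(\Omega)}+C(\sigma)\|h\|_{H^{m-1}(\Omega)},
\]
with $C$ independent of $\sigma$.

Since $H^m(\Omega)$ embeds compactly in $H^{m-1}(\Omega)$, Nussbaum's formula \cite{Nussbaum} shows that the essential growth bound is at most $-1$. By \cite[Theorem V.3.1]{EN}, the spectrum of $L$ in $\{\mathrm{Re}\,\lambda\ge-1/2\}$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup splits accordingly. Choose $\delta$ so that none of them has real part in $[-2\delta,0)$. Let $\Pi$ be the spectral projection for those with nonnegative real part. The inner product comes from a rescaled Jordan basis.
\end{proof}

Smooth symmetric pairs are dense in $H$. We may therefore choose a space $\cU$ of such pairs which $\Pi$ maps isomorphically onto $\Pi H$, and put $|U|=|\Pi U|$. Take the data of Lemma \ref{data}, and add to (\ref{boot}) the assumption
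\begin{equation}\label{boot2}
\|f\|_H\le K_1\tau^\delta.
\end{equation}
The remaining constants are chosen in the order $K_1$, $\eta$, $(\epsilon,j)$, $k$, $\tau_0$. Below, $o(1)$ tends to zero with $\tau_0$, uniformly in $t$, $x$ and $U$.

Both (\ref{boot}) and (\ref{boot2}) hold strictly at $t_0$. For the last inequality of (\ref{boot}), note that Lemma \ref{data} gives $\tau W_t=\tau\pa_t\log\bar s+o(1)$ where $\Theta\le\tau_0^{1/2}$, and $\tau W_t=o(1)$ elsewhere. We claim that both assumptions improve as long as
\begin{equation}\label{exit}
|\Pi f|\le\tau^\delta.
\end{equation}

\textbf{Step 1.} The core. On $\Omega$ we have $\pa_\sigma f=Lf+\mathcal N$, where $\mathcal N$ is the sum of $(\mathsf e_{1h},\mathsf e_2)$ and
\[
\tau\Big(\nabla_h\big(\bar s(e^\phi-1-\phi)\big),\ \ \bar s(e^\phi-1)\nabla_h\cdot w+\bar s(e^\phi-1-\phi)\nabla_h\cdot\bar v\Big).
\]
Interpolating (\ref{boot2}) with (\ref{int}) gives $\|f\|_{H^{m+1}(\Omega)}\le C\tau^{3\delta/4}$. With Lemma \ref{err},
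\begin{equation}\label{force}
\|\mathcal N\|_H\le C\tau^{3\delta/2}.
\end{equation}
Duhamel's formula now yields $\|(1-\Pi)f\|_H\le C_1\tau^\delta+C\tau^{3\delta/2}$, with $C_1$ independent of $K_1$. Together with (\ref{exit}), this improves (\ref{boot2}) when $K_1$ is large.

\textbf{Step 2.} The inner zone. We show that, for a small $\eta\in(0,a)$,
\begin{equation}\label{inner}
|D^\beta f|\le C\tau^{\delta/4}\quad\text{where }\Theta\le\tau^{1-\eta},\qquad \beta_0=0,\ |\beta|\le3.
\end{equation}
Put $S=s-\bar s$. Then
\[
w_t=\nabla_hS+\frac{\mathsf e_{1h}}\tau,\qquad \Big(\frac S{s\bar s}\Big)_t=\nabla_h\cdot w+\frac{\mathsf e_2}{\tau s}.
\]
Where $\Theta\le1$, the density $\mathcal D=|w|^2+S^2/(s\bar s)\sim|f|^2$ satisfies
\[
\mathcal D_t-2\nabla_h\cdot(Sw)\le(C_2\mathcal D+C\tau^a)/\tau,\qquad |2Sw|\le\sqrt{s\bar s}\,\mathcal D,
\]
and $C_2$ depends only on $K$ and the profile.

Fix a time $t=-\tau$, and set $\tau'=\min(\tau_0,\tau^{1-2\eta})$. Integrate this inequality over the shrinking cylinders
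\[
r\le(C\tau^{1-\eta})^a+\tfrac12R\tilde\tau^a,\qquad |z|\le(C\tau^{1-\eta})^{1/4},\qquad \tau\le\tilde\tau\le\tau'.
\]
By (\ref{R}), the boundary flux has the favorable sign. If $\tau'<\tau_0$, the cylinder at $\tilde\tau=\tau'$ lies in $\Omega$. Otherwise it lies in $\{\Theta\le\tau_0^{1/2}\}$. In both cases $\mathcal D\le C\tau'^{2\delta}$ on it, by (\ref{boot2}) or Lemma \ref{data}(iii).

Since $\tau'/\tau\le\tau^{-2\eta}$, Gronwall's inequality bounds the integral of $\mathcal D\,dy$ over the last cylinder by $C\tau^{2\delta-(2C_2+6)\eta}$. This is at most $C\tau^\delta$ for small $\eta$. Interpolation with (\ref{int}) on unit cubes in $y$ gives (\ref{inner}).

\textbf{Step 3.} The outer zone. Where $\Theta\ge\tau^{1-\eta}$ we have $\tau^{1-a}s\le K\tau^{\eta(1-a)}$. For small $\epsilon$, Lemma \ref{err} and (\ref{int}) give
\begin{equation}\label{outer}
|D^\beta(\tau v_t,\tau W_t)|\le C\tau^{\eta/2},\qquad |\beta|\le3.
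\end{equation}
A fixed point $x$ stays in this zone once it has entered it. After the time of entry, $\Theta_1$ changes only by a factor $1+o(1)$. Integrating (\ref{outer}), we see that $v$ and $W$ change by $o(1)$, and that their scaled spatial derivatives of order at most three increase by at most $o(1)$. At the time of entry these quantities are controlled by (\ref{inner}) or by the data. The same integration applies to $v_3$ in all of space, since $\tau\pa_tv_3=\mathsf e_{13}$.

Thus the second bound in (\ref{boot}), and the spatial part of the first, hold everywhere with a constant determined by the profile and Lemma \ref{data}(i). By Lemma \ref{err},
\[
\tau(v_t,W_t)=\big(\tau\nabla_hs,\ 0,\ \tau s\nabla_h\cdot v_h\big)+o(1),
\]
and this identity may be differentiated. It converts each time derivative into a spatial one. So the first two bounds in (\ref{boot}) improve if $K$ was chosen large. Finally, $\tau W_t\le1-c_0+o(1)$ in the inner zone by (\ref{sym}) and (\ref{inner}), and $\tau W_t=o(1)$ in the outer zone. This proves the claim.

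\textbf{Step 4.} The choice of $U$. By Steps 1--3 and the continuation criterion of Section 2, the solution exists and satisfies (\ref{boot}) and (\ref{boot2}) until (\ref{exit}) fails or $t$ reaches $0$.

Suppose that for every $|U|\le2$ there is a first time $t_*(U)\in[t_0,0)$ at which $|\Pi f|\ge\tau^\delta$. When equality holds there, Lemma \ref{spec} and (\ref{force}) give
\[
\frac d{d\sigma}\big(\tau^{-2\delta}|\Pi f|^2\big)\ge2\delta-\delta-C\tau^{\delta/2}>0.
\]
Hence $t_*$ is continuous, and so is the map
\[
U\longmapsto\Pi f(t_*)/|\Pi f(t_*)|
\]
from the ball $|U|\le2$ to the unit sphere of $\Pi H$. On $|U|=2$, Lemma \ref{data}(iii) shows that $t_*=t_0$ and that this map equals $\Pi U/2+o(1)$. Its restriction to the boundary thus has nonzero degree, which is impossible. (If $\Pi=0$, there is nothing to choose.)

For some $U$, therefore, the solution exists on $[t_0,0)$ and satisfies (\ref{boot}) and (\ref{boot2}) throughout. At the origin $s\sim\tau^{a-1}$ and $N\to I_h$. On $\Omega$, $v_h$ converges to $\bar v$ in $C^1_y$, and $\pa_{y_3}\bar v\not\equiv0$ because $V'(0)>0$. Also $|\nabla_hv|\le C\tau^{-a}$ and $|\pa_zv|\le C\tau^{-1/4}$. It follows that $\|\nabla\times v\|_{L^\infty}\sim\tau^{-1/4}$ and $\|\pa_zv\|\ge c\tau^{a-1/8}$.

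After translating time and restoring $\kappa$, we have proved the main result.

\begin{theorem}\label{main}
Let $\mu>0$, and let $W$ satisfy (\ref{W}). There are $a\in(0,1/10)$, $T\in(0,\infty)$ and data $v_0,E_0\in C_c^\infty(\R^3)$, satisfying (\ref{con}) and $\sup|I+E_0|^2<J$, with the following properties. The solution of (\ref{sys}) is smooth on $[0,T)\times\R^3$, and $v$ and $F$ are bounded. As $t\uparrow T$,
\begin{gather*}
J-|F(t,0)|^2\sim(T-t)^{1-a},\qquad (\Sigma_{11}-\Sigma_{33})(t,0)\sim(T-t)^{a-1},\\
\|\nabla\times v(t)\|_{L^\infty}\sim(T-t)^{-1/4},\qquad \|\nabla v(t)\|\ge c(T-t)^{a-1/8}.
\end{gather*}
In particular, the elastic energy density, the deviatoric elastic stress, the vorticity and the $H^1$ norm of the velocity all blow up at time $T$.
\end{theorem}

\section{Small Energy and the Hookean Model}

The global existence theorem of \cite{LLZ} assumes smallness in $H^2$. For the energies (\ref{W}), this cannot be replaced by smallness of the physical energy. Nor does it help to modify the Hookean law only at very large strains.

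\begin{theorem}\label{small}
Let $\mu>0$.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$, the data in Theorem \ref{main} can be chosen with support in $\{|x|\le\varepsilon\}$ and with $\frac12\|v_0\|^2+\int W(F_0)\,dx\le\varepsilon$.
\item[(ii)] For every $M>2$, there is a convex isotropic energy which equals $\frac12(|F|^2-3)$ for $|F|\le M$ and for which Theorem \ref{main} holds.
\end{enumerate}
\end{theorem}

\begin{proof}
If $(v,F)$ solves (\ref{sys}) with viscosity $\mu/\ell$, then $(v,F)(t/\ell,x/\ell)$ solves it with viscosity $\mu$. By Lemma \ref{data}(i), our data have support and energy bounded independently of the viscosity. The rescaling multiplies the radius of the support by $\ell$ and the energy by $\ell^3$. This proves (i).

For (ii), let $J=M^2+2$. Take $W=\Psi(|F|^2)$ with $\Psi(3)=0$ and $\Psi'(d)=\frac12+\chi(d)/(J-d)$. Here $\chi$ is smooth and nondecreasing, equal to $0$ for $d\le M^2$ and to $1$ for $d\ge M^2+1$. Then $W$ is convex and satisfies (\ref{W}).
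\end{proof}

\begin{remark}
These results do not decide the question for the exactly Hookean energy. In that case bounded $v$ and $F$ already guarantee continuation \cite{WXYY}, so a singularity would have to be of a different kind. We also make no claim in two dimensions, or in the presence of the FENE-P relaxation term. The data are selected by adjusting finitely many parameters, and we do not claim that the blowup is stable.
\end{remark}

\end{document}
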